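\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\TT}{\mathbb T}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\Ch}{\mathcal C}
\newcommand{\s}{\mathfrak s}
\newcommand{\as}{\boldsymbol\alpha}
\newcommand{\bs}{\boldsymbol\beta}
\newcommand{\ds}{\boldsymbol\delta}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Diff}{Diff}
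\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\SpinC}{\mathrm{Spin}^c}

\begin{document}
\title[Higher naturality in Heegaard Floer homology]{Higher Naturality and Diffeomorphism Groups in Heegaard Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Heegaard Floer homology, link Floer homology, and sutured Floer homology over~$\FF_2$ are natural to all orders. Counts of holomorphic polygons assign a homotopy coherent local system of chain complexes to every bundle of balanced sutured manifolds, based links, or 3-manifolds with a basepoint and an oriented tangent plane. This lifts the mapping class group action of Juh\'asz, Thurston, and Zemke to a coherent action of the diffeomorphism group, which carries strictly more information.

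The proof uses a contractible space of Heegaard surfaces built from tunnel systems. We also show that the handleswap axiom for strong Heegaard invariants follows from the other three axioms.
\end{abstract}

\maketitle

\section{Introduction}

Ozsv\'ath and Szab\'o~\cite{OS04} defined Heegaard Floer homology for closed 3-manifolds. It has counterparts for knots and links \cite{OSknots, Ras, OSlinks} and for sutured manifolds~\cite{Juh06}. Each of these is the homology of a complex that depends on a Heegaard diagram. Juh\'asz, Thurston, and Zemke~\cite{JTZ} proved that the homology groups of any two diagrams are canonically isomorphic, and hence that mapping class groups act on them. In this paper, we show that the complex itself can be defined using a contractible space of choices.

\subsection{Motivation}
By~\cite{JTZ}, a bundle of based 3-manifolds over a space~$K$ gives a representation of~$\pi_1(K)$ on Floer homology. Hendricks and Manolescu~\cite{HM} lifted this to the homotopy category of complexes. Gartner~\cite{Gar} extended it to integer coefficients up to sign, and Abouzaid and Manolescu~\cite{AM} fixed the signs. There are also versions for the involutive theory~\cite{HHSZ} and the real theory~\cite{GM}.

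These are statements of first order: they say that certain compositions of maps are homotopic. To define the Floer homology of a family, or of a group action, one needs the homotopies themselves, homotopies between them, and so on. Hendricks and Manolescu call this naturality to infinite order. It has remained open; see Ye~\cite{Ye} for a recent discussion. The proof in~\cite{JTZ} rests on the classification of bifurcations in 2-parameter families of gradients, and does not extend to arbitrarily many parameters.

The following definition records the required homotopies. Here $R$ is $\FF$ or~$\FF[U]$, and a complex is a finitely generated free differential $R$-module.

\begin{definition}\label{def:nerve}
A $k$-simplex of $\Ch(R)$ consists of complexes $C_0,\dots,C_k$ and maps $f_I \colon C_{\min I} \to C_{\max I}$, for $I \subset \{0,\dots,k\}$ with $|I| \ge 2$, such that each $f_{\{i,j\}}$ is a homotopy equivalence and
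\begin{equation}\label{eq:nerve}
\partial f_I + f_I \partial = \sum_j \bigl( f_{I \setminus j} + f_{I_{\ge j}} \circ f_{I_{\le j}} \bigr).
\end{equation}
The sum is over the $j \in I$ other than $\min I$ and $\max I$. A \emph{local system} on~$K$ is a map $K \to |\Ch(R)|$.
\end{definition}

Thus $\Ch(R)$ is the largest Kan complex in the dg nerve of the category of complexes \cite[Section~1.3.1]{Lur}. A local system on~$BG$ is a homotopy coherent action of~$G$.

\subsection{Statement of results}
We use the notation of~\cite{JTZ}, and the numbering of its arXiv version. The sutured manifold $(M,\gamma)$ and the complex~$\CF$ are as in one of the following cases. Each suture is either \emph{blocked} or \emph{weighted}. Holomorphic curves avoid the basepoints of blocked sutures, and $U$ records their multiplicity at the others.
\begin{itemize}
\item[(S)] $(M,\gamma)$ is balanced, all sutures are blocked, $R = \FF$, and $\CF$ is the sutured Floer complex. This includes the hat versions for 3-manifolds and links.
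\item[(L)] $(M,\gamma) = S^3(L,\mathbf p,\mathbf q)$ is a link complement, exactly the sutures at~$\mathbf p$ are weighted, $R = \FF[U]$, and $\CF = \mathit{CFL}^-$.
\item[(C)] $(M,\gamma) = Y(p,V)$ is the blowup of a closed 3-manifold at~$p$, with one weighted suture given by an oriented plane $V < T_pY$. Here $R = \FF[U]$ and $\CF = \CF^-$.
\end{itemize}
Fix a $\SpinC$ structure~$\s$ on $(M,\gamma)$, on~$S^3$, or on~$Y$, respectively. Let $G$ be the topological group of diffeomorphisms of $(M,\gamma)$ that preserve~$\s$ and the set of weighted sutures. By a \emph{bundle} we mean a fiber bundle $E \to K$ with fiber $(M,\gamma)$ and structure group~$G$, where $K$ is a countable, locally finite simplicial complex.

\begin{theorem}\label{thm:main}
For every bundle $E \to K$, counts of holomorphic polygons in Heegaard diagrams of the fibers define a local system
\[
\CF(E) \colon K \to |\Ch(R)|
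\]
with the following properties.
\begin{enumerate}
\item Its homotopy class is independent of all choices, and commutes with pullback.
\item Its value at $x \in K$ is $\CF(E_x,\s)$. Up to chain homotopy, its parallel transport along paths is given by the diffeomorphism maps of~\cite{JTZ}.
\item If $E$ has a global diagram (Definition~\ref{def:datum}), then $\CF(E)$ is equivalent to the locally constant family of complexes of that diagram.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:action}
The action of $\pi_0(G)$ on Floer homology has a canonical lift to a homotopy coherent action of~$G$ on $\CF(M,\gamma,\s)$.
\end{corollary}

\begin{proof}
Since $G$ is a second countable Fr\'echet manifold, $BG$ is weakly equivalent to a countable, locally finite complex~\cite{Mil}. Apply Theorem~\ref{thm:main} to the universal bundle.
\end{proof}

Inducing from the stabilizers, we obtain an action of the whole diffeomorphism group on the sum over all~$\s$. The complexes $\CF^\infty$ and $\CF^+$ are functorially determined by~$\CF^-$, so $\Diff(Y,p,V)$ acts coherently on all four versions. For links, $\Diff(S^3,L,\mathbf p)$ acts, as the space of choices of~$\mathbf q$ is contractible. For gradings, see Remark~\ref{rem:grading}.

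Over a field, any action on homology lifts to the chain level for a trivial reason: one can use the zero differential. The content of Theorem~\ref{thm:main} is that holomorphic curves give a well-defined lift. It differs from the trivial one.

\begin{proposition}\label{prop:example}
There is a bundle of balanced sutured manifolds over $\RR P^2$ whose monodromy on sutured Floer homology is trivial, and for which $\CF(E)$ is not null-homotopic.
\end{proposition}

The topological input is a Reidemeister--Singer theorem with any number of parameters. A \emph{Heegaard family} (Definition~\ref{def:family}) gives a Heegaard surface in each fiber, which changes only by isotopy and by the birth and death of thin tunnels.

\begin{theorem}\label{thm:families}
Let $E \to K$ be a bundle, and let $K_0 \subset K$ be closed, possibly empty. Every Heegaard family defined near~$K_0$ agrees near~$K_0$ with one defined over all of~$K$.
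\end{theorem}

Our last result is independent of the others. The central theorem of \cite[Theorem~2.38]{JTZ} makes an arbitrary invariant of Heegaard diagrams natural, provided that it satisfies four axioms. The fourth is the hardest to verify in~\cite{JTZ}, and it can be omitted.

\begin{theorem}\label{thm:handleswap}
A weak Heegaard invariant that satisfies the Functoriality, Commutativity, and Continuity Axioms of \cite[Definition~2.32]{JTZ} is handleswap invariant.
\end{theorem}

We point out the limits of Theorem~\ref{thm:main}. Its proof uses first order naturality, and does not reprove it. We work only over~$\FF$, and do not claim that the higher homotopies are independent of the plane~$V$. Our Heegaard surfaces have a marked $\alpha$-side, and we do not compare $\CF(E)$ with the Floer theory of an arbitrary bundle of Heegaard surfaces. In particular, we do not construct the coherent conjugation symmetry that a $\mathrm{Pin}(2)$-equivariant theory would also require.

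\subsection{Outline}
In Section~\ref{sec:tunnels}, we prove Theorem~\ref{thm:families} by general position. The method follows the treatment of surgery data by Galatius and Randal-Williams~\cite{GRW14}. In Section~\ref{sec:diagrams}, we write the birth of a set of tunnels as a 1-handle map followed by a single triangle map. This avoids breaking it into Heegaard moves. Section~\ref{sec:polygons} contains the analysis. Its main result is that polygon counts do not change when tunnels are born.

We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}. The higher homotopies exist because certain Floer groups vanish above their top degree, an idea used by Manolescu and Ozsv\'ath~\cite{MO} to fill hypercubes of attaching curves. For earlier constructions of family and equivariant Floer homology in which the underlying manifold keeps its topology, see Hutchings~\cite{Hut} and Hendricks, Lipshitz, and Sarkar~\cite{HLS}. We prove Proposition~\ref{prop:example} in Section~\ref{sec:example}, and Theorem~\ref{thm:handleswap} in Appendix~\ref{app}.

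\section{Tunnel systems}\label{sec:tunnels}

\subsection{Tunnels}
Write $R_\pm = R_\pm(\gamma)$, and choose a collar of $\partial R_-$. Collapsing each boundary circle of~$R_-$ to a \emph{basepoint} gives a closed surface~$\widehat R$, in which the collar becomes a union of disks. Let $\ell$ be the union of the boundaries of these disks, where in case~(L) we omit the disks with weighted basepoints. Then $\ell$ meets every component of~$R_-$, and each point of~$\ell$ is joined to a basepoint by a \emph{radius}. In a bundle, we choose the collars fiberwise and use local trivializations that preserve them.

Let $\Lambda$ be the following graph in the half-plane $\{0\} \times \RR \times [0,\infty)$. In cases (S) and~(L), it is a semicircle with both ends on the boundary. In case~(C), it is a circle joined to the boundary by a segment.

\begin{definition}
A \emph{tunnel} is the germ along~$\Lambda$ of an orientation preserving embedding of $\RR^2 \times [0,\infty)$ in~$M$ that takes the boundary to~$R_-$, and takes the line through each end of~$\Lambda$ in the first coordinate direction into~$\ell$. The images of the ends are its \emph{feet}. A \emph{parallel copy} is obtained by a small translation in the first coordinate.

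A \emph{system} is a finite set~$A$ of tunnels for which the images of~$\Lambda$ are disjoint. Let $\Sigma_A$ be the frontier of a regular neighborhood of $R_- \cup A$, and let $B_A$ be the closure of the complement of this neighborhood. We call $A$ \emph{complete} if $|A| \ge 3$ and $B_A$ is obtained from $R_+ \times I$ by attaching 1-handles. A system~$S$ \emph{completes} a system~$\bar A$ if their tunnels are disjoint and $S \cup A$ is complete for every subset $A \subset \bar A$.
\end{definition}

If $A$ is complete, then $\Sigma_A$ is a Heegaard surface.

\begin{lemma}\label{lem:complete}
If $\bar A \sqcup S_0$ is a system, then some $S \supset S_0$ completes~$\bar A$.
\end{lemma}

\begin{proof}
The sutured manifold $B_{\bar A \cup S_0}$ has a Heegaard splitting \cite[Lemma~2.14]{JTZ}, which we may stabilize. So there are at least three arcs with ends on $\Sigma_{\bar A \cup S_0}$ whose removal leaves $R_+ \times I$ with 1-handles attached. We can slide all the ends to~$\ell$. In case~(C), the surface is connected, and we also slide one end of each arc onto that arc. This gives $S_1 \supset S_0$ such that $\bar A \cup S_1$ is complete. Let $S$ consist of~$S_1$ and a parallel copy of each tunnel of~$\bar A$. Then $S$ is isotopic to $\bar A \cup S_1$, so it is complete.

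It remains to see that adding a parallel copy of a tunnel preserves completeness. Let $P$ be a regular neighborhood of~$\Lambda$ in the half-plane. Up to isotopy, the new complement is the union of the old one and the gap $P \times I$ between the two copies, glued along the frontier of~$P$ times~$I$. As $P$ is obtained from a collar of its frontier by attaching one band, this adds a 1-handle.
\end{proof}

\subsection{Heegaard families}
The following combines \cite[Proposition~2.8]{GRW18} with \cite[Lemma~2.2]{Wei}.

\begin{lemma}\label{lem:micro}
Let $\mathcal Y$ be a semisimplicial set, $K$ a CW complex, and $\mathcal X \subset \mathcal Y \times K$ a semisimplicial subspace that is open in each degree. If all fibers of $|\mathcal X| \to K$ are contractible, then this map is a Serre fibration and a weak equivalence. In particular, it has a section, which is unique up to homotopy.
\end{lemma}

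\begin{definition}\label{def:family}
A \emph{Heegaard family} assigns to each $x \in K$ a system $\bar A(x)$ in~$E_x$, with weights $t_a \in [0,1/2]$ for $a \in \bar A(x)$, such that the following hold.
\begin{enumerate}
\item The system $A(x) = \{\, a \in \bar A(x) : t_a > 0 \,\}$ is complete.
\item The weighted system $\bar A(x)$ extends continuously to the fibers near~$x$. For $y$ near~$x$, the weighted system $\bar A(y)$ is obtained from this extension by omitting some tunnels of weight zero.
\end{enumerate}
The tunnels in $\bar A(x) \setminus A(x)$ are called \emph{dormant}.
\end{definition}

Thus $A(x) \subset A(y) \subset \bar A(y) \subset \bar A(x)$ for $y$ near~$x$.

\begin{proof}[Proof of Theorem~\ref{thm:families}]
By induction over the simplices of~$K$, it suffices to extend the family to a neighborhood of $K_0 \cup \sigma$ for a simplex~$\sigma$. Trivialize~$E$ over a compact polyhedral neighborhood~$K'$ of~$\sigma$. Choose $\rho \colon K \to [0,1]$ equal to~$1$ near~$K_0$ and supported where the family is defined. Redefine $\bar A(x) = \emptyset$ outside $\supp \rho$.

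Generically, two graphs in a 3-manifold are disjoint, and so are two finite subsets of~$\ell$. Hence there is a countable set of pairwise disjoint tunnels in~$M$ that is $C^1$-dense among all tunnels. Let $\mathcal P$ be the poset of its finite subsets. For $S \in \mathcal P$, the set
\[
O_S = \{\, x \in K' : S \text{ completes } \bar A(x) \,\}
\]
is open. Completing a system is an open condition on~$S$ as well. So, by Lemma~\ref{lem:complete}, the poset $\{\, S : x \in O_S \,\}$ is non-empty and directed for each~$x$, and is therefore contractible. Lemma~\ref{lem:micro} gives a map $K' \to |\mathcal P|$ whose barycentric coordinate~$b_S$ vanishes outside~$O_S$ for every~$S$. Only finitely many~$b_S$ are non-zero; let $\delta > 0$ be less than the reciprocal of their number.

Choose $\rho' \colon K \to [0,1/2]$ positive near~$\sigma$ and supported in the interior of~$K'$. For each tunnel~$s$ in our countable set, let
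\[
t_s = (1-\rho)\,\rho' \sum_{S \ni s} \max(b_S - \delta, 0).
\]
Multiply the old weights by~$\rho$, and add~$s$ with weight~$t_s$ over $\supp t_s$. There $s$ is disjoint from~$\bar A(x)$. Let $S(x)$ be the largest~$S$ with $b_S(x) > \delta$. Near $K_0 \cup \sigma$, the tunnels of positive weight form one of the systems $A(x)$, $A(x) \cup S(x)$, or~$S(x)$, all of which are complete. Nothing has changed near~$K_0$.
\end{proof}

\subsection{The Riemann surfaces of a family}\label{sec:surfaces}
In cases (S) and~(L), let $Q$ be the sphere $\CC/\ZZ \cup \{\pm i\infty\}$ with marked points~$\pm i\infty$. In case~(C), let $Q$ be the torus $\CC/(\ZZ + i\ZZ)$ with marked point $q = i/2$. Let $N \subset Q$ be the annulus $|\im z| < 1/4$, and fix coordinate disks $|\eta| < 1$ around the marked points, disjoint from~$N$.

Given a Heegaard family, choose a fiberwise complex structure on~$\widehat R$. Also choose, continuously in~$x$, disjoint holomorphic disks $|\zeta| < 1$ around the feet of~$\bar A(x)$. Each disk should miss the basepoints and the radii of the other feet, and its real axis should point in the first coordinate direction of the tunnel. Like the collars, these choices extend from a neighborhood of any closed subset of~$K$.

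Let $\Sigma(x)$ be obtained from~$\widehat R$ by attaching a copy~$Q_a$ of~$Q$ for each $a \in A(x)$. At each foot, we remove the disks $|\zeta| \le t_a$ and $|\eta| \le t_a$, and glue by $\zeta\eta = t_a$. The germs of the tunnels identify $\Sigma(x)$, up to isotopy, with $\Sigma_{A(x)}$ with its boundary circles collapsed. The core of~$N_a$ corresponds to a meridian of~$a$. Let $Z(x) \subset \Sigma(x)$ be the union of the basepoints and the radii of the dormant feet.

For $0 \le \eps < 1/20$, let $\alpha_a^\eps \subset N_a$ be the curve $\im z = \eps \sin(2\pi \re z)$. We call these curves \emph{translates}. Any two of them meet in the same two points~$\theta^\pm$. We label these so that $\theta^+$ has the higher grading for the pair $(\alpha_a^\eps,\alpha_a^{\eps'})$ whenever $\eps < \eps'$. Let $\as = \{\, \alpha_a^0 : a \in A(x) \,\}$.

\begin{definition}
Let $A \subset A(x)$ be complete. An attaching set $\bs$ in $\Sigma(x) \setminus Z(x)$ has \emph{type $(A,\eps)$} if it contains $\alpha_a^\eps$ for every $a \in A(x) \setminus A$, and its other curves miss these annuli~$N_a$ and become an attaching set for~$B_A$ when the translates are compressed.

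A \emph{chain} is a sequence $\bs_0,\dots,\bs_k$ of types $(A_j,\eps_j)$, where $A_0 \subset \dots \subset A_k$ and $0 < \eps_0 < \dots < \eps_k$. We put $\bs_{-1} = \as$, $A_{-1} = \emptyset$, and $\eps_{-1} = 0$, and call $-1,\dots,k$ the \emph{labels}. All curves must meet transversely, and three curves may pass through a point only if they are all translates.
\end{definition}

\section{Heegaard multi-diagrams}\label{sec:diagrams}

In this section, we fix $x \in K$, and study chains on $\Sigma(x)$ at the level of homology.

\subsection{Canceling handles}\label{sec:cancel}
We use the following known results. All equalities of maps are up to chain homotopy.
\begin{itemize}
\item[(N1)] The complexes of the embedded diagrams of a sutured manifold are related by a transitive system of \emph{canonical equivalences}. An isotopy of the Heegaard surface induces the canonical equivalence. See \cite{JTZ}, \cite[Proposition~2.3]{HM}, and~\cite{ZemLink}.
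\item[(N2)] Let $C$ be obtained from $\Sigma \times I$ by attaching 1-handles, with new boundary~$\Sigma'$ and belt circles~$\ds$. For long necks, $\x \mapsto \x \times \theta^+ \times \dots \times \theta^+$ defines a map
\[
F_C \colon \CF(\Sigma,\as,\bs) \to \CF(\Sigma',\as \cup \ds,\bs \cup \ds).
\]
It is the map of the corresponding 4-dimensional 1-handle cobordism. So it depends only on~$C$ relative to its boundary, and not on the handle decomposition. These maps compose, and commute with triangle maps. See \cite[Section~4]{OS06}, \cite[Theorems A, B, and~C, and Section~8]{ZemGraph}, \cite{Juh16}, and~\cite{ZemLink}.
\item[(N3)] A 1-handle map, followed by the triangle map of the standard canceling 2-handle, is the stabilization map \cite[Lemma~4.16]{OS06}.
\end{itemize}
We also use that the Floer homology of the double of a compression body, in its torsion $\SpinC$ structure, is $H_*(T^m) \otimes R$ for some~$m$; cf.~\cite[Lemma~9.2]{JTZ}. We grade it so that its \emph{top class}~$\Theta$ has degree zero, and $U$ has degree~$-2$. Then it vanishes in positive degrees.

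\begin{lemma}\label{lem:cancel}
Let $(\Sigma,\as,\bs)$ be a diagram with $\beta$-compression body~$B$. Let $B = C \cup_{\Sigma'} B'$ be a Heegaard splitting of~$B$, with attaching sets $\ds$ and~$\bs'$. Then $(\Sigma',\bs \cup \ds,\bs')$ is a diagram of the double of~$B$, and the composite
\[
\CF(\Sigma,\as,\bs) \xrightarrow{F_C} \CF(\Sigma',\as \cup \ds,\bs \cup \ds) \longrightarrow \CF(\Sigma',\as \cup \ds,\bs')
\]
with the triangle map of~$\Theta$ is the canonical equivalence. For each $\SpinC$ structure~$\mathfrak t$, there are homotopy classes of triangles from the stabilization of~$\mathfrak t$ and the torsion structure to~$\mathfrak t$.
\end{lemma}

\begin{proof}
The compression body of $\bs \cup \ds$ is $C$ with a copy of~$B$ glued along~$\Sigma$, which gives the first claim. Call the composite $\psi(\Sigma')$. By (N2) and associativity, it is independent of the attaching sets. By (N1) and~(N2), an isotopy of~$\Sigma'$ in~$B$ changes it by the canonical equivalence. If $\Sigma''$ is a stabilization of~$\Sigma'$, then $\psi(\Sigma'')$ is $\psi(\Sigma')$ followed by the stabilization map. This follows from (N2), associativity, and~(N3), where the latter is also used to write the new top class as a product.

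If $\Sigma'$ is parallel to~$\Sigma$, then $\psi(\Sigma')$ is the canonical equivalence by definition. The general case follows from the Reidemeister--Singer theorem for~$B$ \cite[Proposition~2.36]{JTZ}. The claim about triangles is unaffected by the same moves, and is clear when $\Sigma'$ is parallel to~$\Sigma$.
\end{proof}

Now consider a chain. For $j \ge 0$, the pair $(\as,\bs_j)$ represents the result of adding 1-handles to~$E_x$. For $0 \le i < j$, the pair $(\bs_i,\bs_j)$ represents the result of adding 1-handles to the double of~$B_{A_i}$, which is again the double of a compression body. We call a generator \emph{distinguished} if it lies in the stabilization of~$\s$ or in the torsion $\SpinC$ structure, respectively.

For $i < j < l$, apply Lemma~\ref{lem:cancel} to the diagram $(\Sigma_{A_j},\bs_i,\bs_j)$ and the Heegaard surface $\Sigma_{A_l}$ of~$B_{A_j}$, and then add the remaining 1-handles. We find that distinguished generators are connected by triangles. Since 1-handle maps and canonical equivalences preserve top classes, we also find that the triangle product satisfies
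\begin{equation}\label{eq:top}
\Theta_{ij} \cdot \Theta_{jl} = \Theta_{il} \quad \text{in homology, for } 0 \le i < j < l.
\end{equation}

\subsection{Gradings}
All domains are required to have multiplicity zero at the blocked basepoints. We write $n_w$ for the total multiplicity at the weighted ones. A domain is \emph{periodic} if its boundary is a sum of whole curves; in case~(C), this includes~$[\Sigma(x)]$.

\begin{lemma}\label{lem:grading}
Consider labels $i_0 < \dots < i_r$ of a chain.
\begin{enumerate}
\item Every periodic domain is a sum of periodic domains of consecutive pairs of labels.
\item If a polygon~$\psi$ has distinguished inputs $\x_1,\dots,\x_r$, then its output~$\y$ is distinguished.
\item If, in addition, $i_0 \ge 0$, then $\gr(\y) - 2n_w(\psi) = \sum_m \gr(\x_m) - \mu(\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the first homology of $\Sigma(x)$ minus the blocked basepoints, and fill in the weighted sutures with 2-handles. Let $H_j$ be the span of~$\bs_j$, and let $P_j \subset H_j$ be the span of the translates for $a \notin A_j$. We claim that, for $0 \le i < j$,
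\begin{equation}\label{eq:spans}
H_j \cap P_i^\perp \subset H_i \subset H_j + P_i,
\end{equation}
where $\perp$ refers to the intersection form. A class in $P_i^\perp$ is represented by a cycle that misses the annuli~$N_a$ for $a \notin A_i$. This cycle lies on both $\Sigma_{A_i}$ and~$\Sigma_{A_j}$. The class is in~$H_j$ if and only if the cycle bounds in~$B_{A_j}$, and likewise for~$i$. Since $B_{A_i}$ is obtained from $B_{A_j}$ by attaching 2-handles along the meridians of $A_j \setminus A_i$, both inclusions follow.

A periodic domain gives a relation $h_0 + \dots + h_r = 0$ with $h_m \in H_{i_m}$. Suppose that $r \ge 2$. The classes $h_0,\dots,h_{r-1}$ lie in $P_{i_{r-1}}^\perp$, hence so does~$h_r$. By~\eqref{eq:spans}, we have $h_r \in H_{i_{r-1}}$. So we can remove the last label by subtracting a periodic domain of the last pair, and (1) follows by induction.

By gluing triangles, we obtain a polygon all of whose corners are distinguished. The $\SpinC$ structure of its output differs from that of~$\y$ by the image of an element of $\sum_m H_{i_m}$ modulo $H_{i_0} + H_{i_r}$. This vanishes by~\eqref{eq:spans}, as $P_{i_m} \subset H_{i_0}$. This proves~(2).

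The difference of the two sides in~(3) does not change when a Whitney disk is attached at a corner. By~(1), it depends only on the labels. It is additive under gluing, and it vanishes for triangles by~\eqref{eq:top}.
\end{proof}

From now on, all generators are distinguished.

\subsection{Admissibility}
In cases (S) and~(L), a chain is \emph{admissible} if it has no non-zero periodic domain $P \ge 0$. In case~(C), let $\mu(P)$ be the change in the index of a polygon when $P$ is added to it. This is linear by Lemma~\ref{lem:grading}(1). We call the chain \emph{admissible} if $\mu(P) > 0$ for every non-zero $P \ge 0$. For two labels, this is the strong admissibility of~\cite{OS04}.

By duality for polyhedral cones, an admissible chain has an area form for which every periodic domain has area zero, or area $\mu(P)$ in case~(C). So there are only finitely many non-negative domains of polygons whose index is below a given bound.

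\begin{lemma}\label{lem:admissible}
Given finitely many admissible chains on~$\Sigma(x)$, there is an attaching set~$\bs_*$ of type $(A(x),\eps_*)$ that can be appended to each of them to give an admissible chain.
\end{lemma}

\begin{proof}
Take $\eps_*$ larger than all the given~$\eps_j$, and start with any attaching set for $B_{A(x)}$. We treat each component of~$Z(x)$ as a single basepoint. In cases (S) and~(L), the claim is \cite[Lemma~9.5]{JTZ}, applied to the complement of the blocked basepoints.

In case~(C), we wind as in \cite[Section~5]{OS04}. For each curve~$\beta$ of~$\bs_*$, choose two thin parallel annuli around a dual curve, so that no region of a given chain is covered by the annuli. Wind $\beta$ along them $m$ times, in opposite directions. For each chain, the space of real periodic domains of the extended chain and the function~$\mu$ do not depend on~$m$. Neither do the multiplicities outside the annuli. If $b$ is the coefficient of~$\beta$ in~$\partial P$, then the multiplicities of~$P$ along the cores of the two annuli change by~$\pm mb$.

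Suppose that, for arbitrarily large~$m$, there is a periodic domain $P_m \ge 0$ of norm one with $\mu(P_m) \le 0$. Then all its coefficients~$b$ are $O(1/m)$. A limit of the~$P_m$ is a non-zero periodic domain $P \ge 0$ of the original chain with $\mu(P) \le 0$, a contradiction. Finally, a small perturbation puts $\bs_*$ in general position.
\end{proof}

\section{Holomorphic polygons}\label{sec:polygons}

\subsection{Regular chains}
Let $n = |A(x)|$ and $X = \Sym^n \Sigma(x)$, and let $\TT_j \subset X$ be the torus of~$\bs_j$. At a configuration of distinct points of $\Sigma(x) \setminus Z(x)$, the tangent space of~$X$ is a sum of $n$ complex lines. A \emph{Beltrami field}~$\nu$ assigns to each of these lines a Beltrami coefficient of norm less than one, and is smooth and compactly supported on the set of such configurations. Beltrami fields form a convex set.

A Beltrami field gives an almost complex structure~$J_\nu$ on~$X$ that preserves the $n$ lines and is standard outside $\supp \nu$. Every divisor $D_p = \{p\} \times \Sym^{n-1}\Sigma(x)$ is $J_\nu$-holomorphic, so holomorphic polygons have non-negative domains. Given an area form, Perutz~\cite[Section~7]{Per} constructs a K\"ahler form on~$X$ that differs from the product form by an exact term supported in an arbitrarily small neighborhood of the diagonal. It tames~$J_\nu$, the tori are Lagrangian, and the energy of a polygon is the area of its domain.

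A \emph{perturbation} of a chain assigns a domain-dependent Beltrami field to every set of at least two labels. These must be supported in one compact set, and be consistent with gluing as in \cite[Section~9]{Sei}. On ends and necks, we only ask for exponential convergence to the data for strips.

A \emph{broken polygon} is a stable tree of holomorphic polygons, strips, disks, and spheres that avoids the blocked basepoints. If it has $r$ inputs and index~$\mu$, its \emph{dimension} is $\mu + r - 2$. For $i < j$, a generator in $\TT_i \cap \TT_j$ is \emph{reduced} if its component in~$N_a$ is~$\theta^+$ for every $a \in A(x) \setminus A_j$. Let $C_{ij}$ be the free $R$-module on the reduced generators, and write $C_j = C_{-1,j}$.

\begin{definition}
An admissible chain with a perturbation is \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] Consider a broken polygon of dimension at most zero that has either a single input or only reduced inputs. Then it is unbroken, has dimension zero, and is cut out transversely.
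\item[(R2)] The operations $m_r$ that count these polygons with weight $U^{n_w}$ send reduced inputs to linear combinations of reduced generators.
\end{itemize}
\end{definition}

The counts are finite by admissibility and Gromov compactness. We do not ask for transversality at all inputs, because it fails for constant polygons at~$\theta^-$.

\begin{lemma}\label{lem:Ainfty}
For a regular chain, the operations $m_r$ satisfy the $A_\infty$ relations on the~$C_{ij}$. The maps $m_1$ and $m_2$ are restrictions of Heegaard Floer differentials and triangle maps.
\end{lemma}

\begin{proof}
No three of the tori meet. With the area form given by admissibility, we are in the exact setting away from the blocked divisors, or in the monotone setting in case~(C). Make a small consistent perturbation among all tame almost complex structures that are standard near the diagonal and the basepoint divisors. Generically, this defines Heegaard Floer operations on all generators, which satisfy the $A_\infty$ relations. By (R1), Gromov compactness, and the implicit function theorem, the operations on reduced inputs have not changed. By~(R2), the relations for reduced inputs involve only these.
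\end{proof}

We will use that a Cauchy--Riemann operator of rank one and non-negative index on a disk with strip-like ends is surjective \cite[Section~11]{Sei}.

\begin{lemma}\label{lem:transverse}
Consider a finite semisimplicial set of regular chains, where faces are given by omitting labels $j \ge 0$. Append $\bs_*$ to each as in Lemma~\ref{lem:admissible}. Then the perturbations extend, compatibly with faces, so that the new chains are regular.
\end{lemma}

\begin{proof}
We proceed by induction on the number of labels. Consistent extensions exist by convexity. We first show that, generically, all unbroken polygons~$u$ involving the label~$*$ are cut out transversely, whatever their inputs. We perturb in a compact set containing a neighborhood of the generators. Near an end, $u$ consists of $n$ distinct branches. If a branch is locally constant with value~$p$, then $u$ lies in~$D_p$ by unique continuation. At a point where all branches have non-zero derivative, variations of~$\nu$ span the target of the linearized operator.

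If $r \ge 2$, no branch is constant, since there are no triple points on~$\bs_*$. So the usual Sard--Smale argument applies. Suppose that $r = 1$, and that the constant branches are $p_1,\dots,p_m$. The same argument, at the regular points of~\cite{FHS}, gives transversality inside $D_{p_1} \cap \dots \cap D_{p_m}$. The operator normal to~$D_{p_i}$ has rank one. Its index is twice the multiplicity of the moving branches at~$p_i$, so it is surjective too.

Now consider a broken polygon as in~(R1) that involves~$*$. It consists of components that involve~$*$, together with their bubbles, and of maximal subtrees that do not. A non-constant component of the first kind has non-negative dimension. The subtrees have reduced inputs, so they have non-negative dimension by~(R1). Each breaking adds one to the total dimension. Bubbles occur only in case~(C), and each adds at least two, so a constant strip with a bubble has positive dimension. This proves~(R1). Condition~(R2) is vacuous, as every generator in $\TT_i \cap \TT_*$ is reduced.
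\end{proof}

\subsection{The birth of tunnels}
For $y$ near~$x$, let $\Sigma^x(y)$ be constructed like $\Sigma(y)$, but using only the tunnels that extend those of~$A(x)$. These surfaces form a locally trivial family. In a \emph{continuous family} of perturbed chains on them, we require the curves and the perturbations to vary continuously in the $C^\infty$ topology, the~$\eps_j$ to be constant, and the supports to stay away from the diagonal and from~$Z(x)$.

Fix $\chi \colon N \to [0,1]$ that is equal to~$1$ for $|\im z| \le 1/20$ and vanishes for $|\im z| \ge 1/10$. Put $S = A(y) \setminus A(x)$. The \emph{stabilization} of a continuous family is the perturbed chain on~$\Sigma(y)$ obtained by adding $\alpha_a^{\eps_j}$ to~$\bs_j$ for each $a \in S$, and replacing each Beltrami field~$\nu$ with
\[
\prod_{a \in S} \chi(z_a) \cdot (\nu \oplus 0).
\]
This formula applies to configurations with exactly one point~$z_a$ in each new annulus, and the field is zero elsewhere. Stabilizing in two steps gives the same result as stabilizing in one.

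\begin{proposition}\label{prop:birth}
Suppose that a continuous family is regular at~$x$. Then its stabilization is regular for all $y$ near~$x$. The map $\x \mapsto \x \times (\theta^+)^S$ identifies the modules $C_{ij}$ and the operations~$m_r$ at $x$ and~$y$. The full complex of a pair of labels at~$y$ is the tensor product of the one at~$x$ with $\langle \theta^+,\theta^- \rangle^{\otimes S}$, where the latter has zero differential.
\end{proposition}

\begin{proof}
The stabilization is admissible. Indeed, a periodic domain $P \ge 0$ restricts to a periodic domain of the same index on~$\Sigma^x(y)$. If the restriction vanishes, then $P$ is supported in the new annuli. There it has area zero, so $P = 0$.

For the rest, it suffices to consider a sequence $y_m \to x$ along which $S$ is constant. After an isotopy, we may assume that the curves on $\Sigma^x(y_m)$ do not depend on~$m$.

\textbf{Step 1.} We first prove the claims for the model $X \times N^S$, with the stabilized tori and perturbation at~$x$. The projections to~$N$ are holomorphic. By the maximum principle, polygons stay where $\chi = 1$, so they are products of polygons in~$X$ and in the annuli.

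Suppose that $r = 1$. In each factor, a non-constant broken strip has positive index. So a broken strip of index at most one is non-constant in exactly one factor. It is either a rigid strip in~$X$, or one of the two bigons from $\theta^+$ to~$\theta^-$ in an annulus. All of these are transverse, and the bigons cancel in pairs.

Suppose that $r \ge 2$ and that the inputs are reduced. For a fixed conformal structure, a polygon in~$N$ with inputs~$\theta^+$ has index~$0$ if its output is~$\theta^+$, and index~$1$ if it is~$\theta^-$. So the dimension of a broken polygon is that of its projection to~$X$, plus the number of new annuli with output~$\theta^-$. Suppose that this is at most zero. By~(R1), the projection is a rigid polygon, and all the new outputs are~$\theta^+$. The components in the annuli then have area zero, so they are constant. Their linearized operators have rank one and index zero, so they are invertible. This proves the claims for the model.

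\textbf{Step 2.} We claim that the polygons at~$y_m$ lie in an open set that embeds in $X \times N^S$, in such a way that they stay in a fixed compact subset, the tori are those of the model, and the almost complex structures and the divisors~$D_p$ converge smoothly to those of the model. Here $p$ ranges over one point in each region of the diagram on~$\Sigma(x)$, including the basepoints.

Assume this for now. A broken polygon of dimension at most zero projects to a class in~$X$ with non-negative domain and index bounded above. There are finitely many such domains. The translates are exact, so the energy is bounded. By Gromov compactness, a sequence of broken polygons as in~(R1) has a subsequence converging to one of the transverse polygons of Step~1. The implicit function theorem then gives (R1) and a bijection of moduli spaces for large~$m$, proving the proposition.

In cases (S) and~(L), the claim is immediate. The radii join the new necks to blocked basepoints without crossing a curve. So polygons have multiplicity zero near the new feet, and on~$Q_a$ outside $|\im z| \le 1/20$. By positivity, they miss the corresponding divisors. They therefore lie in the product of $N^S$ and the symmetric product of the complement of the feet, as do the polygons of the model.

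\textbf{Step 3.} It remains to prove the claim in case~(C). The surfaces $\Sigma(y_m)$ converge to the stable curve obtained by attaching the tori~$Q_a$ to $\Sigma(x)$ at nodes. So they are fibers of its Kuranishi family, whose base we call~$\Delta$, and the identifications converge smoothly away from the nodes. All fibers are of compact type. Hence the line bundles of degree~$n$ on $\Sigma(x)$ and degree one on each~$Q_a$, together with their deformations, form a smooth family $\Pic \to \Delta$ of compact complex tori.

Let $W \to \Pic$ be the space of pairs $(L,[\phi])$, where $\phi$ is a non-zero section of~$L$. Represent the derived direct image of a Poincar\'e bundle by a map of vector bundles $V^0 \to V^1$. Then $W$ is the zero set of the induced section of $\mathcal O(1) \otimes V^1$ on $\mathbb P(V^0)$. So $W$ is proper over~$\Delta$, and the fiber corresponding to~$y_m$ is $\Sym^{n+|S|}\Sigma(y_m)$. The degree of~$L$ equals the genus, so the expected dimension of the fibers is $n + |S|$.

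On the central fiber, suppose that $L|_{Q_a} = \mathcal O(z_a)$ with $z_a \ne q$ for all~$a$. Then $L|_{Q_a}(-q)$ has no cohomology. So restricting sections to $\Sigma(x)$ is an isomorphism, also in families. This open part of the central fiber of~$W$ is therefore $X \times (Q \setminus q)^S$ as a complex space. It is smooth of the expected dimension, so $W \to \Delta$ is a submersion along it. Divisors of the given multidegree that miss the nodes form an open subset of~$W$, on which this identification is the obvious one. We can thus trivialize $W$ smoothly near $X \times \overline N{}^S$, using the obvious trivialization near the tori and the supports of the perturbation. This gives the required open sets and convergence.

Finally, we confine the polygons. There is a smooth trivialization
\[
\Pic \cong \Delta \times \Pic^n\Sigma(x) \times Q^S
\]
that is real affine on fibers. Let $h_a \colon W \to \RR/\ZZ$ be the coordinate $\im z_a$. On each fiber, $dh_a = \im \Omega$ for a closed holomorphic 1-form~$\Omega$. For large~$m$, the tori and the supports of the perturbation lie in $\{ |h_a| < 1/6 \}$. Given a broken polygon~$u$, lift $h_a \circ u$ to a real function~$h$ with $|h| < 1/6$ on the boundary.

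Suppose that $h > 1/5$ somewhere, and choose a regular value $c \in (1/6,1/5)$ that is not attained at a node. Near the non-empty curve $\{h = c\}$, the form $u^*\Omega$ is holomorphic, with imaginary part $dh \neq 0$. So $\re u^*\Omega$ is nowhere zero along the oriented boundary of $\{h \ge c\}$, and has constant sign there. As it is closed, this contradicts Stokes' theorem. The same applies to~$-h$. Hence $u$ lies in the set where $|h_a| \le 1/5$ for all~$a$. Since $W$ is proper over~$\Delta$, these sets converge to a compact subset of $X \times N^S$.
\end{proof}

\section{The space of Floer data is contractible}\label{sec:proof}

In this section, we prove Theorem~\ref{thm:main}. Fix a Heegaard family on~$E$, and the choices of Subsection~\ref{sec:surfaces}.

Given a regular chain at~$y$, let
\[
\iota_j \colon C_j \to \CF(E_y,\s)
\]
be the inclusion into $\CF(\Sigma(y),\as,\bs_j)$, followed by the triangle map of the top class from $\bs_j$ to an attaching set for~$B_{A(y)}$. By \eqref{eq:top} and associativity, its homotopy class does not depend on that attaching set. By~(N1), the complexes $\CF(E_y,\s)$ are locally constant in the homotopy category, with parallel transport given by the diffeomorphism maps.

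\begin{definition}\label{def:datum}
A \emph{Floer datum} of dimension~$k$ over an open set $O \subset K$ consists of a regular chain $\bs_0,\dots,\bs_k$ at each point of~$O$, and elements $\Theta_I \in C_{\min I,\max I}$ of degree $|I| - 2$, for $I \subset \{0,\dots,k\}$ with $|I| \ge 2$. These satisfy the following.
\begin{itemize}
\item[(F1)] Near each $x \in O$, the chains are the stabilization of a continuous family. The reduced generators thus form a covering of~$O$. This covering is trivialized, and the $m_r$ and~$\Theta_I$ are constant in the trivialization.
\item[(F2)] Each $\Theta_{\{i,j\}}$ represents the top class, and
\begin{equation}\label{eq:MC}
\sum m_r(\Theta_{I_1},\dots,\Theta_{I_r}) = \sum_j \Theta_{I \setminus j}.
\end{equation}
On the left, we sum over the ways of writing $I = I_1 \cup \dots \cup I_r$ with $r \ge 1$ and $\max I_m = \min I_{m+1}$. On the right, $j$ is as in~\eqref{eq:nerve}.
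\item[(F3)] Each $\iota_j$ is a homotopy equivalence, and is locally constant up to homotopy.
\end{itemize}
A \emph{global diagram} is a family of regular chains with $k = 0$ over all of~$K$ that is locally a Floer datum. Its generators may form a non-trivial covering.
\end{definition}

A Floer datum over a non-empty set gives a $k$-simplex of~$\Ch(R)$, with complexes~$C_j$ and maps
\begin{equation}\label{eq:f}
f_I(\x) = \sum m_{r+1}(\x,\Theta_{I_1},\dots,\Theta_{I_r}).
\end{equation}
Indeed, \eqref{eq:nerve} follows from~\eqref{eq:MC} and the $A_\infty$ relations. By \eqref{eq:top} and associativity,
\begin{equation}\label{eq:iota}
\iota_j \circ f_{\{i,j\}} \simeq \iota_i,
\end{equation}
so $f_{\{i,j\}}$ is a homotopy equivalence by~(F3).

We organize the data into a semisimplicial set~$\mathcal Y$. A $k$-simplex assigns to each non-empty $I \subset \{0,\dots,k\}$ a Floer datum $\xi_I$ with labels~$I$ over a non-empty open set~$O_I$. For $I' \subset I$, we require that $O_I \subset O_{I'}$, and that $\xi_{I'}$ restricts to the corresponding face of~$\xi_I$. Formula~\eqref{eq:f} defines a map $\mathcal Y \to \Ch(R)$. Let $\mathcal X \subset \mathcal Y \times K$ consist of the pairs $(\xi,x)$ with $x \in O_{\{0,\dots,k\}}$. It is open in each degree.

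\begin{proposition}\label{prop:contractible}
Every fiber of $|\mathcal X| \to K$ is contractible.
\end{proposition}

\begin{proof}
We show that every finite subcomplex of the fiber over~$x$, including the empty one, extends to a cone. Choose $\bs_*$ and the new perturbations at~$x$ using Lemmas \ref{lem:admissible} and~\ref{lem:transverse}. By~(F1), the given data come from continuous families on~$\Sigma^x(y)$. We extend $\bs_*$ using a local trivialization. The inductive extension of the perturbations can be carried out in continuous families, by convexity. We only require genericity at~$x$.

Next, we construct $\Theta_I$ at~$x$ for the sets~$I$ containing~$*$, by induction on~$|I|$. We make one choice for each simplex of the subcomplex. Since $A_* = A(x)$, the module $C_{i*}$ is the full Floer complex, and its homology vanishes in positive degrees. For $|I| = 2$, take a cycle of degree zero representing the top class.

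For $|I| \ge 3$, equation~\eqref{eq:MC} has the form $m_1\Theta_I = o_I$, where $o_I$ involves only proper subsets of~$I$. By the $A_\infty$ relations and the equations for these subsets, $o_I$ is a cycle. By Lemma~\ref{lem:grading}, the operation~$m_r$ has degree $r - 2$, so $o_I$ has degree $|I| - 3$. If $|I| = 3$, it is a boundary by~\eqref{eq:top}. If $|I| > 3$, it is a boundary because its degree is positive. So $\Theta_I$ exists.

Now stabilize the new families. By Proposition~\ref{prop:birth}, they are regular and satisfy~(F2) on a neighborhood of~$x$. They satisfy~(F1) at every point of a smaller neighborhood, since stabilization can be done in two steps.

It remains to check (F3) for the new vertex. The diagrams $(\Sigma^x(y),\as,\bs_*)$ form a continuous family of regular diagrams of the fibers. So parallel transport near~$x$ is the identity on generators. The inclusion $C_* \subset \CF(\Sigma(y),\as,\bs_*)$ is $\x \mapsto \x \times (\theta^+)^S$, which is the 1-handle map of~(N2). Indeed, Proposition~\ref{prop:birth} also applies when the weights are varied independently, so the necks can be lengthened one at a time without changing the complex. In case~(C), the cut-off~$\chi$ differs from that of \cite[Section~10]{OS04}. The gluing theorem there applies uniformly along a path of cut-offs, since the limiting curves are always those of Step~1.

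By Lemma~\ref{lem:cancel}, the map $\iota_*$ at~$y$ is therefore the canonical equivalence for the diagram $(\Sigma^x(y),\as,\bs_*)$. This proves~(F3). Finally, we shrink the finitely many new open sets so that they are nested as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A Heegaard family exists by Theorem~\ref{thm:families}. By Proposition~\ref{prop:contractible} and Lemma~\ref{lem:micro}, the map $|\mathcal X| \to K$ has a section, unique up to homotopy. We define $\CF(E)$ to be the composite
\[
K \to |\mathcal X| \to |\mathcal Y| \to |\Ch(R)|.
\]

Heegaard families, the auxiliary choices, and Floer data can all be pulled back, and this does not change the simplices~\eqref{eq:f}. So the construction commutes with pullback. By Theorem~\ref{thm:families}, any two sets of choices over~$K$ extend to $K \times [0,1]$. Pulling back to the two ends shows that they give homotopic maps. This proves~(1).

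By (F3) and~\eqref{eq:iota}, the maps~$\iota_j$ define an isomorphism in the homotopy category between our local system on~$|\mathcal X|$ and the pullback of the family $\CF(E_x,\s)$. This proves~(2).

For~(3), let $v$ be a global diagram. Define $\mathcal X^v$ like~$\mathcal X$, but using Floer data with an additional initial vertex that is a restriction of~$v$ and is never omitted. The proof of Proposition~\ref{prop:contractible} shows that $|\mathcal X^v| \to K$ has contractible fibers. Forgetting~$v$ gives a map $\mathcal X^v \to \mathcal X$, so we can compute $\CF(E)$ using a section of~$|\mathcal X^v|$. There the maps~$f_I$ for which $I$ contains~$v$ form an equivalence from the complexes of~$v$ to our local system.
\end{proof}

\begin{remark}\label{rem:grading}
The proof of Lemma~\ref{lem:grading}(3) also applies to $i_0 = -1$, modulo the divisibility of~$c_1(\s)$. Suppose that $\CF(M,\gamma,\s)$ has an absolute homological grading preserved by~$G$, as in case~(L), or in case~(C) for torsion~$\s$. Grade each~$C_j$ so that $\iota_j$ has degree zero. Then $f_I$ has degree $|I| - 2$, and $\CF(E)$ takes values in graded complexes.
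\end{remark}

\section{An example}\label{sec:example}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Take two oriented rectangles with boundaries
\[
a \xrightarrow{\alpha} c \xrightarrow{\beta} b \xrightarrow{\alpha} d \xrightarrow{\beta} a
\qquad\text{and}\qquad
a \xrightarrow{\alpha} d \xrightarrow{\beta} b \xrightarrow{\alpha} c \xrightarrow{\beta} a.
\]
Identify vertices with the same name, and thicken the result to an oriented surface with boundary in which the rectangles occupy opposite quadrants at each vertex. The $\alpha$-edges form one simple closed curve, and so do the $\beta$-edges. All regions other than the rectangles meet the boundary, so this is a balanced sutured diagram.

Consider the double cover with curves $\alpha_i$ and $\beta_i$ for $i \in \ZZ/2$, in which the lifts of the vertices are $a_i, b_i \in \alpha_i \cap \beta_i$ and $c_i, d_i \in \alpha_i \cap \beta_{i+1}$. The boundaries of both rectangles lift to closed curves, so this cover exists. It defines a balanced sutured manifold~$M$ with a free involution~$\tau$. Write $uv$ for the generator $\{u_0,v_1\}$. The generators are
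\[
aa,\ bb,\ cc,\ dd,\ ab,\ ba,\ cd,\ dc,
\]
and $\tau(uv) = vu$.

Each of the four rectangles upstairs leads from two lifts of $\{a,b\}$ to two lifts of $\{c,d\}$. Hence a non-zero, non-negative domain between generators is a single rectangle. In particular, the diagram is admissible. For any complex structure, a rectangle has a unique holomorphic representative up to translation. It is transverse, since its normal operator has rank one and index one. Reversing the orientation if necessary, the only non-zero differentials are
\[
\partial(ab) = \partial(ba) = cd + dc.
\]
So, as a complex with involution, this is the cellular chain complex of four fixed points and a circle with the antipodal action. Its homology has dimension six, and $\tau$ acts trivially on it.

Stabilize the original diagram once next to the boundary, which does not change the complex upstairs. Represent its $\alpha$-side by two tunnels, and lift them. This gives a $\tau$-invariant complete system in~$M$. Making all other choices invariantly, with $\nu = 0$, we obtain a global diagram on the bundle $E = S^2 \times_{\ZZ/2} M$ over~$\RR P^2$.

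Let $\s$ be the $\SpinC$ structure of~$ab$. It is preserved by~$\tau$, and its summand consists of the circle and some number~$e$ of the fixed points. By Theorem~\ref{thm:main}(3), the homology of $\RR P^2$ with coefficients in $\CF(E)$ has dimension
\[
3e + \dim H_*(S^2 \times_{\ZZ/2} S^1;\FF) = 3e + 4.
\]
A null-homotopic local system would give $3(e+2)$.
\end{proof}

\appendix
\section{The handleswap axiom}\label{app}

In this appendix, we prove Theorem~\ref{thm:handleswap}. The Commutativity Axiom concerns the five types of rectangle in \cite[Definition~2.29]{JTZ}. They say that $\alpha$-equivalences commute with $\beta$-equivalences~(1), that both commute with stabilizations~(2) and with diffeomorphisms~(3), that disjoint stabilizations commute~(4), and that stabilizations commute with diffeomorphisms~(5).

\begin{proof}[Proof of Theorem~\ref{thm:handleswap}]
Let $F$ be the invariant, and let $H$ be the first diagram of a simple handleswap. The handleswap takes place in a genus two surface~$P$ with one boundary component. The curves of~$H$ in~$P$ lie in disjoint punctured tori $T_1$ and~$T_2$, each of which is a stabilization. Capping off~$P$ gives the genus two Heegaard splitting of~$S^3$. Let $\Gamma$ be the group of mapping classes of the capped surface that extend over both handlebodies, and let $\widetilde\Gamma$ be its preimage in the mapping class group of $(P,\partial P)$.

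For $\varphi \in \widetilde\Gamma$, the diagram $\varphi(H)$ is related to~$H$ by an $\alpha$-equivalence and a $\beta$-equivalence. Let $\rho(\varphi)$ be the automorphism of~$F(H)$ obtained by following $F(\varphi)$ with the maps of these equivalences. By Continuity, Functoriality, and the rectangles of types (1) and~(3), this is a well-defined homomorphism. The diffeomorphism~$g$ of the handleswap lies in~$\widetilde\Gamma$, and handleswap invariance says that $\rho(g) = 1$. We show that $\rho$ is trivial. There are two basic cases.

First, suppose that $\varphi$ preserves $T_1 \cup T_2$ and both attaching sets. It may exchange the tori. Then it descends to a diffeomorphism of the twice destabilized diagram. This is supported in a disk, so it induces the identity by Continuity. The rectangles of types (4) and~(5) give $\rho(\varphi) = 1$.

Second, suppose that $\varphi$ pushes the capping disk around a simple loop that misses~$T_2$ and is parallel, in the capped surface, to one of the curves in~$T_1$. Then $\varphi$ is a product of opposite Dehn twists along two curves, which become isotopic when $T_2$ is replaced with a disk. So $\varphi$ descends to a diffeomorphism of the destabilized diagram~$H'$ that is isotopic to the identity. Both $H$ and $\varphi(H)$ are stabilizations of the isotopy diagram~$H'$. Two rectangles of type~(2), with identity edges at~$H'$, show that the equivalences from $\varphi(H)$ to~$H$ intertwine the stabilization maps. By a rectangle of type~(5) and Continuity, so does $F(\varphi)$. Hence $\rho(\varphi) = 1$. The same holds with $T_1$ and $T_2$ exchanged.

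By the Birman exact sequence, the kernel of $\widetilde\Gamma \to \Gamma$ is generated by four maps of the second kind and the twist along~$\partial P$, which is of the first kind. So $\rho$ descends to~$\Gamma$. Let $\Gamma_0 < \Gamma$ be the stabilizer of the curve separating $T_1$ from~$T_2$. Each torus contains a unique non-separating meridian of each handlebody. So every element of~$\Gamma_0$ has a lift of the first kind, and $\rho$ is trivial on~$\Gamma_0$.

By the theorem of Goeritz, as proved by Scharlemann~\cite{Sch}, and the presentation of Akbas~\cite{Akb}, the group $\Gamma$ is generated by~$\Gamma_0$ and an element~$\delta$ of order three. These satisfy $\delta = \kappa\delta^2\kappa$, where $\kappa \in \Gamma_0$ is an involution exchanging the tori. Hence $\rho(\delta) = \rho(\delta)^2$, so $\rho(\delta) = 1$, and $\rho$ is trivial.
\end{proof}

\end{document}
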